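# Learning Arbitrary Gaussian Mixtures with Nearly Optimal Robustness in Singly Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that takes an ε-corrupted sample from any mixture of $k$ Gaussians in $\mathbb R^d$ and returns a mixture of $k$ Gaussians within total variation distance $\varepsilon(\log 1/\varepsilon)^{\mathrm{poly}(k)}$. It needs no separation and no lower bound on the weights. Its running time is $2^{\mathrm{poly}(k)}d^{O(k)}$ times a fixed polynomial in $1/\varepsilon$ and the logarithm of the scale of the parameters. In this generality, the best previous error was $\varepsilon^{c_k}$, and the best previous running time was doubly exponential in $k$ even without outliers. We also show that polynomial-time statistical query algorithms must incur error $\Omega(\varepsilon\log^k(1/\varepsilon))$.

## 1. Introduction

An *ε-corrupted sample* from $p$ is an i.i.d. sample in which an adversary, after seeing it, has replaced an ε fraction of the points. We want to learn a Gaussian mixture $p=\sum_{i\le k}w_iN(\mu_i,\Sigma_i)$ from such a sample. Two basic questions have remained open.

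**Can the error be made nearly linear in ε?** Error $\Omega(\varepsilon)$ is unavoidable. Liu and Moitra [LM20] achieved error $\varepsilon^{c_k}$, for a small $c_k>0$, under assumptions on the weights and the separation. Bakshi, Diakonikolas, Jia, Kane, Kothari and Vempala [B+22] achieved $\varepsilon^{c_k}$ for arbitrary mixtures. Liu and Moitra [LM21] then asked for $\tilde O(\varepsilon)$. They obtained it when the weights are bounded below by a constant and all variances lie within $\mathrm{polylog}(1/\varepsilon)$ factors of 1. Their output is not a Gaussian mixture.

**Can the running time be made singly exponential in $k$?** This was open even without outliers. To reach error α, the algorithm of [B+22], which improves on Moitra and Valiant [MV10], takes time $d^{O(k)}(1/\alpha)^{f(k)}$ with $f(k)$ at least exponential in $k$. Chen, Kontonis and Shah [CKS25] asked whether this doubly exponential bound can be improved. For τ-well-conditioned mixtures with weights at least $1/\mathrm{poly}(k)$, they construct a sampler in time $d^{\mathrm{poly}(k\tau/\alpha)}$. The recent algorithms of [HC26] and [DD26] require a common spherical covariance.

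We answer both questions. Throughout, $d\ge2$ and $\varepsilon\le 1/10$. All constants in $O(\cdot)$ and $\mathrm{poly}(\cdot)$ are absolute unless stated otherwise. Time is counted in the real-number model, with Gaussian sampling, elementary functions and spectral decompositions available.

**Theorem 1.** Let $p$ be a mixture of $k$ Gaussians, and let $\kappa\ge2$ satisfy $|\mu_i|\le\kappa$ and $\kappa^{-1}I\preceq\Sigma_i\preceq\kappa I$. There is an algorithm that takes $k,\varepsilon,\kappa$ and an ε-corrupted sample of size $d^{O(k)}/\varepsilon^2$, and runs in time
$$2^{\mathrm{poly}(k)}\,d^{O(k)}\,\mathrm{poly}(1/\varepsilon,\log\kappa).$$
With probability 0.99 it outputs a mixture $p'$ of at most $k$ Gaussians with
$$d_{TV}(p,p')\le\varepsilon\,(\log 1/\varepsilon)^{\mathrm{poly}(k)}.$$
Singular covariances are allowed if the entries of the $\mu_i,\Sigma_i$ are rationals with a known bound on their bit length. That bound then replaces $\log\kappa$.

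**Corollary 2.** Without outliers, every such mixture can be properly learned to error $\alpha\le 1/10$ in time $2^{\mathrm{poly}(k)}d^{O(k)}\mathrm{poly}(1/\alpha,\log\kappa)$.

This follows by taking $\varepsilon=\alpha/(\log 1/\alpha)^{\mathrm{poly}(k)}\ge2^{-\mathrm{poly}(k)}\alpha^2$. The exponent of $1/\alpha$ no longer depends on $k$. The factor $d^{\Omega(k)}$ is necessary for statistical query (SQ) algorithms [DKS17].

**Theorem 3.** Suppose the components are nonsingular, and all weights and all total variation distances between components are at least γ. If $\varepsilon\le(\gamma/2)^{\mathrm{poly}(k)}$, then with the resources of Theorem 1 we can recover every weight, and every component in total variation, to within γ.

A logarithmic factor whose exponent grows with $k$ is also necessary for SQ algorithms.

**Theorem 4.** For all $k,M\ge1$ there is $c>0$ such that the following holds for $\varepsilon<c$ and all large $d$. Suppose an SQ algorithm, given any distribution ε-close to a mixture of $k$ Gaussians, learns the mixture to error $c\,\varepsilon\log^k(1/\varepsilon)$. Then it makes $2^{d^{\Omega(1)}}$ queries or a query of tolerance $d^{-\Omega(M)}$.

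### Method and credit

The proof uses no sum-of-squares programs and has three main parts.

1. **A linear moment inequality (§3).** Moments of degree at most $4k-2$ control the difference of two mixtures linearly, with no dependence on $d$. We use the generating functions of [LM20]. Earlier inequalities of this kind are in [LM21] and, for location mixtures, [DWYZ23]. Wronskians were used to count zeros of exponential sums in [VPT75].

2. **Proper fitting with linear loss (§4).** The gradients and Hessians of the noisy moment polynomial at a few random points yield a $\mathrm{poly}(k)$-dimensional space. This space contains the parameters of a good fit, even when it is far from the true parameters. Contractions of moment tensors were used to find subspaces in [B+22, HC26].

3. **Annealing (§5–6).** We add Gaussian noise until all components nearly coincide, then remove it slowly and track them. This replaces clustering. The idea comes from diffusion-based learners [CKS25, GKL25]. Our alternation between estimating moments and estimating their covariance comes from [LM21]. Gaussian reweighting appears in [BV08].

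## 2. Preliminaries

The letters $C,c$ denote positive absolute constants, and $\mathrm{poly}(x)$ means $Cx^C$. Put $\ell=\log(1/\varepsilon)>2$, $m=4k$ and $\phi=N(0,I)$. We identify measures with their densities. The distance between two Gaussians is their total variation distance.

Let $Z=(X+iY)/\sqrt2$, where $X,Y\sim\phi$ are independent. For an entire function $F$ on $\mathbb C^d$, put $\|F\|^2=\mathbb E|F(Z)|^2$. The monomials $z^\alpha/\sqrt{\alpha!}$ are orthonormal. Hence every polynomial $P$ satisfies
$$\mathbb E|\nabla P(Z)|^2\le(\deg P)\|P\|^2.$$
Write $F_n$ for the homogeneous part of degree $n$, and $F_{\le n}$ for the truncation.

Let $h_\alpha$ be the orthonormal Hermite polynomials. The *transform* of a signed measure $r$ is
$$\hat r(z)=\int e^{z\cdot x-z\cdot z/2}\,dr(x)=\sum_\alpha\Big(\int h_\alpha\,dr\Big)\frac{z^\alpha}{\sqrt{\alpha!}}.$$
If $r/\phi\in L^2(\phi)$, then
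$$\|r\|_1\le\|r/\phi\|_{L^2(\phi)}=\|\hat r\|.\tag{1}$$

An *exponent* is a real polynomial $q=a+b$ with $a(z)=\mu\cdot z$ and $b(z)=\frac12z^TSz$, where $S$ is symmetric. It has $\|q\|^2=|\mu|^2+\frac12\|S\|_F^2$. The transform of $N(\mu,I+S)$ is $e^q$.

A *formal mixture of radius $R$* is a sum $\sum w_ie^{q_i}$ with $w_i\in[0,1]$ and $\|q_i\|\le R$. We do not require $I+S_i\succeq0$.

We use the following known facts. In (F1) and (F2), $P\neq0$ is a scalar- or vector-valued polynomial of degree at most $n$ in a Gaussian vector.

**(F1) Hypercontractivity** [O14]. For $t\ge2$, $\|P\|_{L^t}\le(t-1)^{n/2}\|P\|_{L^2}$. Also $\|\sum c_jh_j\|_{L^4(\phi)}^2\le\sum3^jc_j^2$.

**(F2) Anticoncentration** [CW01]. $\Pr[|P|\le u\|P\|_{L^2}]\le Cnu^{1/n}$. Consequently, $\|P\|_{L^2}\le(Cn)^n\|P1_E\|_{L^2}$ for every event $E$ of probability at least $1/2$.

**(F3) Nearby Gaussians** (see [AAL23]). There is a constant $0<\rho_1\le1/4$ such that, among Gaussians within $\rho_1$ of φ, the following metrics agree up to absolute constant factors:
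$$d_{TV},\qquad|\mu-\mu'|+\|\Sigma-\Sigma'\|_F,\qquad|\Sigma^{-1}\mu-\Sigma'^{-1}\mu'|+\|\Sigma^{-1}-\Sigma'^{-1}\|_F.$$
This set of Gaussians contains a ball of constant radius about φ in each metric. Its members $G$ satisfy $\frac12I\preceq\Sigma\preceq2I$ and $\|G/\phi\|_{L^2(\phi)}\le2$.

**(F4) Uniform convergence** [AB99, GJ95]. For a class of sets of VC dimension $V$, a sample of size $C(V+\log1/\beta)/u^2$ estimates all probabilities to within $u$, with probability $1-\beta$. Suppose membership is decided by the signs of $s$ polynomials of degree at most $D$ in $N$ real parameters. Then $V=O(N\log(2sD))$.

**(F5) Polynomial systems** [R92]. Consider $s$ polynomial inequalities of degree at most $D$ in $N$ variables, inside a ball of radius $r$. One can decide feasibility, and find a point within $u$ of a solution, in time $(2sD)^{O(N)}\log(2+r/u)$.

**(F6) Sign changes** [KMV10]. A nonzero real linear combination of $K$ univariate Gaussian densities changes sign at most $2K-2$ times. The cited result assumes distinct variances. Sign changes survive small perturbations, so the general case follows.

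## 3. A linear moment inequality

For a sum $F=\sum_jc_je^{q_j}$ and an index set $J$, write $F^J=\sum_{j\in J}c_je^{q_j}$.

**Theorem 5.** There is an absolute constant $\rho_0>0$ with the following property. Let $F=\sum_{j\le K}c_je^{q_j}$, with arbitrary real $c_j$ and exponents satisfying $\|q_j\|\le R$, where $R\ge2$. Put $\eta=\|F_{\le2K-2}\|$.

(a) For every $n$, $\|F_{\le n}\|\le R^{\mathrm{poly}(K+n)}\eta$.

(b) Let $0<s\le1$. Suppose $\|q_i\|\le\rho_0$ for all $i\in J$, and $\|q_i-q_j\|\ge s$ for all $i\in J$, $j\notin J$. Then $\|F^J\|\le(R/s)^{\mathrm{poly}(K)}\eta$.

### 3.1 One variable

Let $\mathcal E(R)$ be the set of functions $f(y)=\sum_{j\le K}c_je^{q_j(y)}$ with $q_j=a_jy+b_jy^2$, where all coefficients are complex and $|a_j|,|b_j|\le R$. Merging terms, we may assume the $q_j$ are distinct. Let $f_n$ be the Taylor coefficients of $f$, and let $M_f(t)=\max_{|y|\le t}|f(y)|$.

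The functions $e^{q_j}$ are linearly independent. The Wronskian of the first $j$ of them is therefore $W_j=P_je^{q_1+\dots+q_j}$, where $P_j$ is a nonzero polynomial of degree at most $\binom j2$. Put $W_0=P_0=1$.

Let $L_j$ be the monic differential operator of order $j$ that annihilates $e^{q_1},\dots,e^{q_j}$. Since $L_{j-1}e^{q_j}=W_j/W_{j-1}$, we have
$$L_j=(\partial-u_j)\cdots(\partial-u_1),\qquad u_j=q_j'+\frac{P_j'}{P_j}-\frac{P_{j-1}'}{P_{j-1}}.$$
The set $\mathcal Z$ of zeros of all the $P_j$ has at most $K^3$ points, and
$$|u_j(y)-q_j'(y)|\le K^2/\operatorname{dist}(y,\mathcal Z).\tag{2}$$

**Lemma 6.** If $f\in\mathcal E(R)$ and $0<u\le1\le t$, then
$$M_f(t)\le(4t/u)^{CK^5}e^{CRt^2}M_f(u).\tag{3}$$
Moreover, there is $m_1=\mathrm{poly}(K)$ such that every $f\in\mathcal E(1)$ satisfies
$$M_f(1)\le2\sum_{n\le m_1}|f_n|.\tag{4}$$

*Proof.* Let $\gamma=1/(100K^3)$. Choose a circle about 0 with radius in $[4,5]$ and a segment $\{te^{i\theta}:\frac12\le t\le5\}$, both at distance at least $2\gamma$ from $\mathcal Z$. This is possible because each zero excludes radii of measure at most $4\gamma$ and angles of measure at most $16\gamma$. Within γ of these curves, $|u_j|\le U:=13R+100K^5$.

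Put $v_j=L_jf$. Then $v_0=f$, $v_K=0$ and $v_{j-1}'=u_jv_{j-1}+v_j$. Apply Cauchy's estimate on discs about $y_0=e^{i\theta}/2$ whose radii decrease from γ in steps of $\gamma/K$. This gives $|v_j(y_0)|\le(2U)^jM_f(1)$.

Every point of the circle is joined to $y_0$ by a path of length at most 21 along the two curves. Grönwall's inequality and the maximum principle give
$$M_f(4)\le(2U)^Ke^{21(U+1)}M_f(1)\le e^{C(K^5+R)}M_f(1).$$
Apply this to $f(\lambda y)\in\mathcal E(R\max(\lambda,\lambda^2))$ for each $\lambda=4^iu<t$, and multiply the inequalities. This proves (3).

For (4), note that $\sum_{n>m_1}|f_n|\le4^{-m_1}M_f(4)\le\frac12M_f(1)$ when $m_1=CK^5$. ∎

**Lemma 7.** Let $f\in\mathcal E(1)$ and $0<s\le1$. Suppose $\max(|a_i-a_j|,|b_i-b_j|)\ge s$ for all $i\in J$, $j\notin J$. Then $M_{f^J}(1)\le(2/s)^{\mathrm{poly}(K)}M_f(1)$.

*Proof.* We may assume that $n_1=|J|$ and $n_2=K-n_1$ are positive. Call $(i,j)$ with $i\in J$, $j\notin J$ a *cross pair*. Let $r=(2/s)^{\mathrm{poly}(K)}$ be sufficiently large. We first treat two special cases:

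- (i) $|b_i-b_j|\ge s$ for all cross pairs.
- (ii) $|a_i-a_j|\ge s$ for all cross pairs, and $|b_j|\le r^{-2}$ for all $j$.

Let $L$ and $L'$ be the monic annihilators of the terms inside and outside $J$. Factor each as above, and let $\mathcal Z$ be the union of their zero sets. Let $\mathcal S(y)$ be the $K\times K$ matrix which, for any analytic $g$, sends $(g^{(i)}(y))_{i<K}$ to
$$\big(((Lg)^{(i)}(y))_{i<n_2},\ ((L'g)^{(i)}(y))_{i<n_1}\big).$$

The entries of $\mathcal S$ are universal polynomials of degree at most $K$ in the derivatives $u_j^{(i)}$, $i<K$. Their coefficients have total size at most $2^{\mathrm{poly}(K)}$. So $\Delta=\det\mathcal S$ is a ratio of polynomials of degree $\mathrm{poly}(K)$. If the $u_j$ were constants $\lambda_j$, then $\mathcal S$ would be a Sylvester matrix, with determinant $\pm\prod_{\text{cross}}(\lambda_i-\lambda_j)$.

*A lower bound far from the origin.* Choose $y_*\in[r,2r]$ at distance at least $r/(4K^3)$ from $\mathcal Z$. In case (i), put $\omega=y_*$ and $\lambda_j=2b_j$. In case (ii), put $\omega=1$ and $\lambda_j=a_j$.

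Substitute $y=y_*+t/\omega$, so that $\partial_y-u_j=\omega(\partial_t-u_j/\omega)$. By (2), $u_j/\omega=\lambda_j+O(K^5/r)$ for $|t|\le1$. Cauchy's estimate bounds the $t$-derivatives of the error. Therefore
$$\Delta(y_*)=\pm\,\omega^{n_1n_2}\Big(\prod_{\text{cross}}(\lambda_i-\lambda_j)+O(2^{\mathrm{poly}(K)}/r)\Big).$$
In particular, $|\Delta(y_*)|\ge s^{K^2}/2$.

*Transfer to the unit scale.* Choose a circle about 0, with radius in $[1,2]$, at distance at least $1/\mathrm{poly}(K)$ from $\mathcal Z$ and from the zeros of Δ. For $y$ on this circle, each zero or pole of Δ contributes a factor of at most $r\,\mathrm{poly}(K)$ to $|\Delta(y_*)/\Delta(y)|$. Hence $|\Delta(y)|\ge(s/2)^{\mathrm{poly}(K)}$.

By (2) and Cauchy's estimate, the entries of $\mathcal S(y)$ are at most $2^{\mathrm{poly}(K)}$. Cramer's rule gives $\|\mathcal S(y)^{-1}\|\le(2/s)^{\mathrm{poly}(K)}$.

Now $Lf^J=0$ and $L'f^J=L'f$. So $\mathcal S(y)$ sends the derivatives of $f^J$ at $y$ to a vector of norm at most $2^{\mathrm{poly}(K)}M_f(3)$. Inequality (3) and the maximum principle finish both special cases.

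*The general case.* Link two indices when $|b_i-b_j|<r^{-2}/K$. For each connected component Γ, case (i), with $r^{-2}/K$ in place of $s$, bounds $f^\Gamma$ in terms of $f$.

Within Γ, the $b_j$ differ by at most $r^{-2}<s$. So cross pairs in Γ satisfy $|a_i-a_j|\ge s$. Multiply $f^\Gamma$ by $e^{-b_jy^2}$ for some $j\in\Gamma$. Case (ii) then bounds $f^{\Gamma\cap J}$ in terms of $f^\Gamma$. Sum over Γ. ∎

**Lemma 8.** If $f\in\mathcal E(1)$ has real $a_j,b_j,c_j$, then $M_f(1)\le2^{\mathrm{poly}(K)}\sum_{n\le2K-2}|f_n|$.

*Proof.* By (3), we may replace $f(y)$ by $f(\tau y)$ for a small absolute constant τ. Then $f=\hat r$ for $r=\sum c_jN(a_j,1+2b_j)$.

Put $g=r/\phi=\sum\sqrt{n!}f_nh_n$ and normalize so that $\|g\|_{L^2(\phi)}=1$. Then $M_f(1)\le\sum|f_n|\le2$. By (F1) and (3), for small τ,
$$\|g\|_{L^4(\phi)}^2\le\sum3^nn!f_n^2=\mathbb E|f(\sqrt3Z)|^2\le2^{\mathrm{poly}(K)}.$$
By the Paley–Zygmund inequality, $|g|\ge1/2$ on a set of φ-measure $\beta\ge2^{-\mathrm{poly}(K)}$.

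By (F6), there is a polynomial $Q$ of degree at most $2K-2$ with $Qg\ge0$ and $\|Q\|_{L^2(\phi)}=1$. By (F2), $|Q|\ge2^{-\mathrm{poly}(K)}$ outside a set of measure $\beta/2$. Therefore
$$2^{-\mathrm{poly}(K)}\le\int Qg\,d\phi\le\Big(\sum_{n\le2K-2}n!f_n^2\Big)^{1/2}.\qquad∎$$

### 3.2 Proof of Theorem 5

Write $q_j=a_j+b_j$ and define
$$R(z)=1+\sum_j(|a_j(z)|+|b_j(z)|),\qquad f_z(y)=F(yz/R(z)).$$
Then $f_z\in\mathcal E(1)$, and its Taylor coefficients are $F_n(z)/R(z)^n$.

**Part (a).** At a real Gaussian point, $b_j$ can have size $\sqrt d$. At the complex point $Z$ it has bounded size, but it is not real, so Lemma 8 does not apply. We construct a random point at which it is both real and bounded.

Take independent $X,Y,W\sim\phi$ and a uniform angle θ. Let $V=\operatorname{span}\{\mu_j,S_jX,S_jY: j\le K\}$, and let $W'$ be the projection of $W$ onto $V^\perp$. Put
$$Z'=(X\cos\theta+Y\sin\theta+iW')/\sqrt2.$$
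By the choice of $V$, all $a_j(Z')$ and $b_j(Z')$ are real.

We claim that every polynomial $P$ of degree at most $n$ satisfies
$$\mathbb E|P(Z')|^2\le(3K+1)^n\|P\|^2.\tag{5}$$
The point $Z'+i(W-W')/\sqrt2$ is distributed as $Z$. Given $X,Y,W',\theta$, the value of $P$ at this point is a polynomial $Q$ in the standard Gaussian vector $W-W'\in V$, and $\dim V\le3K$. Expand $Q$ in Hermite polynomials and use $|h_\alpha(0)|\le1$. This gives $|Q(0)|^2\le(3K+1)^n\mathbb E|Q|^2$, which proves (5).

Conversely, $F_n(Z')$ is a trigonometric polynomial in θ. Its coefficient of $e^{in\theta}$ is $2^{-n}F_n((X-iY)/\sqrt2)$. Hence
$$\|F_n\|^2\le4^n\,\mathbb E|F_n(Z')|^2.$$

Lemma 8 applied to $f_{Z'}$, with Cauchy's estimate, gives
$$|F_n(Z')|\le2^{\mathrm{poly}(K)}R(Z')^n\sum_{l\le2K-2}|F_l(Z')|.$$
Apply (5) to powers of $a_j$, $b_j$ and $F_l$, and then use (F1). This gives
$$\mathbb E R(Z')^{4n}\le R^{\mathrm{poly}(K+n)},\qquad \mathbb E|F_l(Z')|^4\le2^{\mathrm{poly}(K)}\eta^4.$$
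Cauchy–Schwarz now proves (a).

**Part (b).** By Markov's inequality and (F2), the following event has probability at least $1/2$: $R(Z)\le R\,\mathrm{poly}(K)$, and $|(q_i-q_j)(Z)|\ge s/\mathrm{poly}(K)$ for all cross pairs. On this event, Lemma 7 and (4), applied to $f_Z$, give
$$|F^J_n(Z)|\le(R/s)^{\mathrm{poly}(K)}\sum_{l\le m_1}|F_l(Z)|\qquad(n\le m_1).$$
By (F2) and part (a), $\|F^J_{\le m_1}\|\le(R/s)^{\mathrm{poly}(K)}\eta$.

It remains to control the higher degrees. Let $\varrho=\max_{j\in J}\max(|a_j(Z)|,|b_j(Z)|)$. Apply (3) to $y\mapsto F^J(yZ)$ with $t=1$ and $u=1/(1+\varrho)$, and then apply (4) at scale $u$:
$$|F^J(Z)|\le2(4+4\varrho)^{CK^5}e^{C\varrho}\sum_{n\le m_1}|F_n^J(Z)|\le2^{\mathrm{poly}(K)}e^{(C+1)\varrho}\sum_{n\le m_1}|F^J_n(Z)|.$$
If $\rho_0$ is a small enough constant, (F1) gives $\mathbb Ee^{4(C+1)\varrho}=O(K)$. Cauchy–Schwarz and (F1) then give $\|F^J\|\le2^{\mathrm{poly}(K)}\|F^J_{\le m_1}\|$. ∎

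## 4. Proper fitting with linear loss

**Theorem 9.** There are $A=2^{\mathrm{poly}(k)}$ and a randomized algorithm Fit with the following behavior. Its input is a real polynomial $g$ of degree at most $m$, an integer $k'\le k$, and numbers $R,\eta>0$. It either reports failure or returns a formal mixture $F'$ with $k'$ terms and radius $AR$ such that
$$\|g-F'_{\le m}\|\le A\eta.$$
If some formal mixture $F$ with $k'$ terms and radius $R$ has $\|g-F_{\le m}\|\le\eta$, then Fit succeeds with probability at least $1/2$. Its running time is $2^{\mathrm{poly}(k)}d^{O(k)}\log(2+R+R^{-1}+\eta^{-1})$.

Repetition makes the failure probability as small as we need.

In the next two lemmas, $\psi=(\psi_1,\dots,\psi_N)$ is a fixed tuple of polynomials of degree at most $m$. For $c\in\mathbb C^N$, write $c\cdot\psi=\sum c_i\psi_i$. The first lemma gives a first-order condition under which a perturbation of ψ preserves every approximate polynomial identity among the $\psi_i$.

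**Lemma 10.** Let $Z_1,\dots,Z_M$ be independent copies of $Z$, with $M\ge\mathrm{poly}(N)$. With probability 0.99, the following holds for all $\Lambda\ge2$ and all $N$-tuples $e$ of polynomials of degree at most 2. Suppose that at least $3M/4$ of the points $z=Z_l$ satisfy
$$\|c\cdot e\|\le\Lambda\,|\nabla(c\cdot\psi)(z)|\quad\text{for all }c\in\mathbb C^N.\tag{6}$$
Then every polynomial $P$ of degree at most $n$ in $N$ variables satisfies
$$\|P(\psi+e)\|\le\Lambda^{\mathrm{poly}(N+m+n)}\|P(\psi)\|.$$

*Proof.* Condition (6) says $\Gamma\preceq\Gamma(z)$, where Γ is the Gram matrix of $e/\Lambda$ and $\Gamma(z)$ is the Gram matrix of the gradients $\nabla\psi_i(z)$. This is decided by the signs of the coefficients of the characteristic polynomial of $\Gamma(z)-\Gamma$. Apply (F4), with the entries of Γ as parameters. With probability 0.99, whenever the hypothesis holds, (6) also holds at a fresh point $Z$ with probability at least $1/2$.

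Let $\xi_1,\xi_2,\dots$ be an orthonormal basis of the span of the $e_i$. Write $e_i=\sum_jB_{ij}\xi_j$ and put $D_j=\sum_iB_{ij}\partial_i$. Use (6) with $c=(\nabla P)(\psi(z))$. By the chain rule,
$$\sum_j|(D_jP)(\psi(z))|^2\le\Lambda^2|\nabla(P\circ\psi)(z)|^2.$$
This holds at $z=Z$ with probability at least $1/2$. So (F2) gives
$$\|(D_jP)(\psi)\|\le(Cmn)^{mn+1}\Lambda\|P(\psi)\|.$$

The last inequality holds for every $P$ of degree at most $n$, so it can be iterated. Finally, Taylor's formula gives
$$P(\psi+e)=\sum_{|\alpha|\le n}(D^\alpha P)(\psi)\,\xi^\alpha/\alpha!.$$
There are at most $(N+1)^n$ terms. By Hölder's inequality and (F1), each has norm at most $3^{mn}(4n)^n\|(D^\alpha P)(\psi)\|$. ∎

The second lemma is a quantitative version of a classical argument about locally linearly dependent operators (see [BŠ99]).

**Lemma 11.** Let $\Pi_z^\perp$ be the orthogonal projection away from $\operatorname{span}_i\nabla\psi_i(z)$. With probability at least 0.9, for all $c\in\mathbb C^N$,
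$$\|\Pi_Z^\perp\nabla^2(c\cdot\psi)(Z)\|_F\le2^{\mathrm{poly}(N+m)}|\nabla(c\cdot\psi)(Z)|.$$

*Proof.* Let $\mathcal J(z)$ be the matrix with columns $\nabla\psi_i(z)$, and let $r$ be its maximal rank. We may assume $r\ge1$. Let $\omega(z)$ be the vector of its $r\times r$ minors. This is a nonzero polynomial of degree at most $Nm$. By Markov's inequality and (F2), with probability 0.9 we have $\omega(Z)\ne0$ and $|\nabla\omega(Z)|\le\Lambda|\omega(Z)|$, where $\Lambda=2^{\mathrm{poly}(N+m)}$.

Fix such a point. Multiply $\mathcal J$ on both sides by constant unitary matrices so that $\mathcal J(Z)$ is diagonal, with nonzero entries $\sigma_1,\dots,\sigma_r>0$. This does not change $|\omega|$ or $|\nabla\omega|$, and $|\omega(Z)|=\prod\sigma_i$.

For $i\le r<j$, consider the leading $r\times r$ minor with row $i$ replaced by row $j$. Its derivative in the variable $z_t$ is $\pm(\partial_t\mathcal J_{ji})|\omega(Z)|/\sigma_i$. Therefore
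$$\sum_t\sum_{i\le r<j}|\partial_t\mathcal J_{ji}|^2/\sigma_i^2\le\Lambda^2.$$
For $i,j>r$ we have $\partial_t\mathcal J_{ji}=0$, because all minors of size $r+1$ vanish identically. By Cauchy–Schwarz,
$$\sum_t|\Pi_Z^\perp(\partial_t\mathcal J)c|^2\le\Lambda^2\sum_{i\le r}\sigma_i^2|c_i|^2=\Lambda^2|\mathcal Jc|^2.$$
In the original coordinates, the vectors $(\partial_t\mathcal J)c$ are the columns of the Hessian of $c\cdot\psi$. ∎

*Proof of Theorem 9.* Identify vectors with linear forms and symmetric matrices with quadratic forms. For a space $U$ of linear forms, let $U^2$ be the span of their pairwise products. The *real span* of a set of complex vectors or matrices means the span of their real and imaginary parts.

**The algorithm.** Draw two independent batches $(Z_l)$ and $(Z_l^*)$ of $\mathrm{poly}(k)$ copies of $Z$, with the second batch sufficiently larger than the first. Compute:

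- $\mathcal H$, the real span of the Hessians $\nabla^2g(Z_l)$;
- $U$, the real span of the gradients $\nabla g(Z_l^*)$ and $\nabla H(Z_l^*)$ for $H\in\mathcal H$;
- $\mathcal W=U+U^2+\mathcal H$, which has dimension $\mathrm{poly}(k)$.

Search for a formal mixture with exponents in $\mathcal W$, radius $AR/2$, and residual at most $A\eta/2$. This is a system of inequalities of degree $O(k)$ in $\mathrm{poly}(k)$ variables. Its coefficients can be computed in time $2^{\mathrm{poly}(k)}d^{O(k)}$. Use (F5) to approximate a solution, and clip the weights to $[0,1]$. The factor 2 absorbs the approximation error.

It remains to show that the system is feasible with probability at least $1/2$. Let $F=\sum w_ie^{a_i+b_i}$ be the promised mixture. We modify its exponents in two steps. These steps are used only in the analysis.

**Step 1.** Take $\psi=(g,a,b)$, where $a=(a_i)$ and $b=(b_i)$. Let $V$ be the real span of all the gradients $\nabla\psi_i(Z_l)$. It contains every $a_i$ and has dimension $\mathrm{poly}(k)$. Let $b_i^*$ be the orthogonal projection of $b_i$ onto $\mathcal H+V^2$, and put $e=(0,0,b^*-b)$.

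Let Π be the projection onto $V$. Every complex symmetric matrix $S$ satisfies $\|S-\Pi S\Pi\|_F\le2\|(I-\Pi)S\|_F$. Suppose the conclusion of Lemma 11 holds at $Z_l$. Then, for every $c$, the Hessian of $c\cdot\psi$ at $Z_l$ lies within $2^{\mathrm{poly}(k)}|\nabla(c\cdot\psi)(Z_l)|$ of the complexification of $V^2$.

That Hessian is a multiple of $\nabla^2g(Z_l)$ plus the Hessian of the corresponding combination of the $b_i$. Projecting away from $\mathcal H+V^2$ gives (6) at $Z_l$, with $\Lambda=2^{\mathrm{poly}(k)}$.

With probability 0.99, this applies to at least three quarters of the batch. By Lemma 10, every $P$ of degree at most $m$ satisfies
$$\|P(g,a,b^*)\|\le2^{\mathrm{poly}(k)}\|P(g,a,b)\|.$$

**Step 2.** Condition on the first batch. Let $v$ be a basis of $V$. Write $a_i=\lambda_i(v)$ and $b_i^*=H_i+Q_i(v)$, where $\lambda_i$ is linear, $Q_i$ is a quadratic form and $H_i\in\mathcal H$.

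Let $v'$ consist of the projections of the members of $v$ onto $U$. Now take $\psi=(g,(H_i),v)$ and $e=(0,0,v'-v)$. At each $Z_l^*$, the gradients of $g$ and of the $H_i$ lie in the complexification of $U$. Projecting $\nabla(c\cdot\psi)(Z_l^*)$ away from $U$ therefore gives $\|c\cdot e\|\le|\nabla(c\cdot\psi)(Z_l^*)|$. So (6) holds on the whole second batch.

Put $a_i'=\lambda_i(v')$ and $b_i'=H_i+Q_i(v')$. Both lie in $\mathcal W$. A polynomial of degree $m$ in $(g,a,b^*)$ is a polynomial of degree at most $2m$ in ψ. Lemma 10 and Step 1 give
$$\|P(g,a',b')\|\le2^{\mathrm{poly}(k)}\|P(g,a,b)\|\quad\text{for all }P\text{ of degree at most }m.$$

Apply this to $P=a_i+b_i$ and to
$$P=g-\sum_iw_i\sum_{s+2t\le m}\frac{a_i^sb_i^t}{s!\,t!}.$$
It shows that $\sum w_ie^{a_i'+b_i'}$ is feasible for a suitable $A=2^{\mathrm{poly}(k)}$. ∎

## 5. Learning near a reference Gaussian

In this section, $p=\sum w_iG_i$ is a mixture of at most $k$ nonsingular Gaussians with total mass at most 1.

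### 5.1 Mixtures of bounded radius

**Lemma 12.** Suppose $F=\hat p$ has known radius $R$, with $2\le R\le\mathrm{poly}(k\ell)$. Suppose we are given a finitely supported measure ν such that
$$|\nu(P>0)-p(P>0)|\le2\varepsilon$$
for all polynomials $P$ of degree at most $2m$. Then we can compute a formal mixture $F'$ with $k$ terms and radius $AR$ such that $\|(F-F')_{\le m}\|\le\ell^{\mathrm{poly}(k)}\varepsilon$.

*Proof.* Let $\Phi=(h_\alpha)_{|\alpha|\le m}$. Any real power series $E$ defines a linear functional on polynomials, sending $h_\alpha$ to the coefficient of $z^\alpha/\sqrt{\alpha!}$ in $E$. Let $\mathsf M(E)$ be this functional applied entrywise to $\Phi\Phi^T$. In particular, $\mathsf M(F)=\int\Phi\Phi^Tdp$. For a unit vector $v$, (F1) gives $\|(v\cdot\Phi)^2\|_{L^2(\phi)}\le3^m$. Hence
$$\|\mathsf M(E)\|_{op}\le3^m\|E_{\le2m}\|.\tag{7}$$

*Tails.* Let $P=\Phi^TY\Phi$, where $Y\succeq0$ has trace 1. By (F1), $\|(e^q)_{\le2m}\|\le(CR)^{2m}$ whenever $\|q\|\le R$. So (7) gives $\int P\,dG_i\le(CR)^{2m}$. Applying (F1) under $G_i$ gives $\|P\|_{L^t(G_i)}\le(2t)^m(CR)^{2m}$. Take $t=\lceil\ell\rceil+2$. By Markov's inequality, there is $B=\ell^{\mathrm{poly}(k)}$ such that every such $P$ satisfies
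$$\int P\,1_{P>B^2}\,dp\le\varepsilon.\tag{8}$$

*One round.* Suppose we know a matrix $\tilde{\mathsf M}$ with $\|\tilde{\mathsf M}-\mathsf M(F)\|_{op}\le\delta$. We use a minimax argument, as in [DKP20].

For each $Y$, deleting the set $\{P>B^2\}$ from ν removes mass at most $3\varepsilon$. The integral of $P$ over what remains is at most
$$\int\min(P,B^2)\,d\nu\le\langle Y,\mathsf M(F)\rangle+2B^2\varepsilon.$$
By the minimax theorem, a single measure $0\le\nu'\le\nu$, missing mass at most $3\varepsilon$, satisfies $\int\Phi\Phi^Td\nu'\preceq\mathsf M(F)+2B^2\varepsilon I$. Deleting also all atoms with $|\Phi|^2>B^2\dim\Phi$ costs at most another $3\varepsilon$.

Now minimize the top eigenvalue of $\int\Phi\Phi^Td\nu'-\tilde{\mathsf M}$ over measures $0\le\nu'\le\nu$ that avoid these atoms and miss mass at most $6\varepsilon$. This is a bounded convex problem. Solving it to accuracy $B^2\varepsilon$ gives $\nu'$ with
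$$\int\Phi\Phi^Td\nu'\preceq\mathsf M(F)+(2\delta+3B^2\varepsilon)I.\tag{9}$$

Let $Q=v\cdot\Phi$ with $|v|=1$, and let $\bar Q$ be $Q$ clipped to $[-B,B]$. Integrating over level sets gives
$$\int\bar Q\,d(\nu'-p)=O(B\varepsilon),\qquad\int\bar Q^2\,d(\nu'-p)=O(B^2\varepsilon).$$
Combining this with (8) and (9),
$$\int(Q-\bar Q)^2d\nu'\le\int(Q^2-\bar Q^2)\,d\nu'=O(\delta+B^2\varepsilon).$$
We also have $\nu'(Q\ne\bar Q)\le3\varepsilon$ and $\int|Q-\bar Q|\,dp\le\varepsilon$. By Cauchy–Schwarz, $\int Q\,d(\nu'-p)=O(\sqrt{\varepsilon\delta}+B\varepsilon)$.

Thus $g=(\widehat{\nu'})_{\le m}$ is within $\eta=C(\sqrt{\varepsilon\delta}+B\varepsilon)$ of $F_{\le m}$. Fit returns $F'$ with $\|(F-F')_{\le m}\|\le(A+1)\eta$. By Theorem 5(a), with $K=2k$, and by (7),
$$\|\mathsf M(F')-\mathsf M(F)\|_{op}\le\ell^{\mathrm{poly}(k)}(\sqrt{\varepsilon\delta}+\varepsilon)\le\delta/2+\ell^{\mathrm{poly}(k)}\varepsilon.$$

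*Iteration.* Start with $\tilde{\mathsf M}=0$ and $\delta=\ell^{\mathrm{poly}(k)}$. After each round, set $\tilde{\mathsf M}=\mathsf M(F')$. After $\mathrm{poly}(k)\,\ell$ rounds, both δ and η are at most $\ell^{\mathrm{poly}(k)}\varepsilon$. ∎

### 5.2 Windows

Fix a constant $\rho_2$ much smaller than $\min(\rho_0,\rho_1)$, and then a constant ρ much smaller than $\rho_2$. A *σ-cover* of $p$ is a set of at most $k$ Gaussians, called *references*, such that every $G_i$ is within σ of one of them.

Suppose we know a ρ-cover. Fix a reference $H$, and choose affine coordinates in which $H=\phi$. Other components may be very wide or very distant in these coordinates. The next lemma reduces to bounded radius.

**Lemma 13.** From the cover we can compute

- a set Ω that is a union of at most $k$ intersections of at most $k$ strict quadratic inequalities, and
- a function $T(x)=e^{-\lambda|\Pi x|^2/2}$, where Π is an orthogonal projection, $\lambda>0$ and $\lambda\operatorname{rank}\Pi\le\rho$,

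with the following property. There is an index set $J$, containing all components within $\rho_1$ of φ, such that $p^T=\sum_{i\in J}w_iTG_i$ satisfies $\|1_\Omega Tp-p^T\|_1\le\varepsilon$. Moreover, $p^T$ is a Gaussian mixture whose transform has radius $\mathrm{poly}(k\ell)$.

*Proof.* Call two Gaussians *adjacent* if $\int\sqrt{GG'}\ge\beta:=\varepsilon^2/(16k)$. Let Γ be the connected component of $H$ in the adjacency graph on the references. Put
$$\Omega=\Big\{x:\max_{H'\in\Gamma}H'(x)>\max_{H'\notin\Gamma}H'(x)\Big\},$$
where an empty maximum is 0. A reference in Γ gives mass at most $k\beta$ to $\Omega^c$. Any other reference gives mass at most $k\beta$ to Ω.

Assign each $G_i$ to a reference $H'$ within ρ of it. By (F3), $G_i(E)\le2\sqrt{H'(E)}$ for every event $E$. Let $J_0$ index the components assigned to Γ. Then
$$\Big\|1_\Omega p-\sum_{i\in J_0}w_iG_i\Big\|_1\le2\sqrt{k\beta}=\varepsilon/2.$$

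*Only a few directions are wide.* For $G=N(\mu,\Sigma)$ and $G'=N(\mu',\Sigma')$, put $S=\Sigma+\Sigma'$ and $E=S^{-1/2}(\Sigma-\Sigma')S^{-1/2}$. Direct integration gives
$$\int\sqrt{GG'}=\det(I-E^2)^{1/4}\exp\big(-\tfrac14|S^{-1/2}(\mu-\mu')|^2\big).$$
So adjacent Gaussians satisfy $\|E\|_F^2+|S^{-1/2}(\mu-\mu')|^2\le4\log(1/\beta)$.

Let $\bar\Sigma$ be the average covariance of the references in Γ. Consider these references together with the components in $J_0$. All their covariances are at most $2k\bar\Sigma$, and any two of them are joined by a path of at most $k+1$ adjacencies. Sum along these paths and average. For some $R_0=\mathrm{poly}(k\ell)$, each of these Gaussians satisfies
$$\|\bar\Sigma^{-1/2}(\Sigma-\bar\Sigma)\bar\Sigma^{-1/2}\|_F\le R_0,\qquad|\bar\Sigma^{-1/2}\mu|\le R_0.$$

Applied to $H$, this gives $\|\bar\Sigma^{-1}-I\|_F\le R_0$. Let Π project onto the eigenvectors of $\bar\Sigma$ with eigenvalue above 2. Then $\operatorname{rank}\Pi\le4R_0^2$. Since $\|\Pi^\perp\bar\Sigma^{1/2}\|_{op}\le\sqrt2$, every $i\in J_0$ satisfies
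$$\|\Pi^\perp(\Sigma_i-I)\Pi^\perp\|_F\le4R_0,\qquad|\Pi^\perp\mu_i|\le2R_0.\tag{10}$$
Put $\lambda=\rho/(4R_0^2)$.

*The effect of the window.* We have $TG_i=\tau_iN(\mu_i',\Sigma_i')$, where $\Sigma_i'=(\Sigma_i^{-1}+\lambda\Pi)^{-1}$. The point $\mu_i'$ minimizes
$$|\Sigma_i^{-1/2}(x-\mu_i)|^2+\lambda|\Pi x|^2.$$
If the minimum value is $v_i$, then $\tau_i\le e^{-v_i/2}$. Let $J=\{i\in J_0:\tau_i\ge\varepsilon/2\}$. The $L^1$ bound follows.

A component within $\rho_1$ of φ is assigned to a reference adjacent to $H$. It also has $\tau_i\ge1-\rho/2-\rho_1\ge1/2$. So it belongs to $J$.

For $i\in J$ we have $v_i=O(\ell)$, and
$$|\Pi\mu_i'|^2\le v_i/\lambda,\qquad|\Pi^\perp(\mu_i'-\mu_i)|^2\le v_i(1+4R_0).$$
With (10), this bounds $|\mu_i'|$ by $\mathrm{poly}(k\ell)$.

Next, $\Pi\Sigma_i'\Pi\preceq\lambda^{-1}I$ and $\Sigma_i'\preceq\Sigma_i$. So (10) gives $\|\Sigma_i'\|_{op}\le\mathrm{poly}(k\ell)$. Finally, $\Sigma_i'-I$ differs from $\Pi^\perp(\Sigma_i-I)\Pi^\perp$ by a matrix of rank at most $3\operatorname{rank}\Pi$ and operator norm at most $\mathrm{poly}(k\ell)$. Hence $\|\Sigma_i'-I\|_F\le\mathrm{poly}(k\ell)$. ∎

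### 5.3 The local learner

Let $\mathcal A$ be the class of unions of at most $k$ intersections of at most $k+2$ sets $\{P>0\}$ with $\deg P\le2m$. This class is invariant under affine maps and has VC dimension $d^{O(k)}$. Put $\|r\|_{\mathcal A}=\sup_{E\in\mathcal A}|r(E)|$.

**Proposition 14.** Suppose we are given a finitely supported ν with $\|\nu-p\|_{\mathcal A}\le\varepsilon$, a ρ-cover, and a reference $H$. We can compute a nonnegative combination $\tilde p$ of at most $k$ Gaussians with the following property.

Regard $p-\tilde p$ as a list of at most $2k$ signed terms. Take any set of terms whose Gaussians lie within $3\rho$ of $H$ and at distance at least $s\in(0,1]$ from the Gaussians of all other terms. In coordinates where $H=\phi$, their sum $r$ satisfies
$$\|\hat r_{\le m}\|\le(\ell/s)^{\mathrm{poly}(k)}\varepsilon.$$

*Proof.* Write $T=\int_0^11_{T>u}\,du$. The sets $\Omega\cap\{T>u\}\cap\{P>0\}$ lie in $\mathcal A$. So $1_\Omega T\nu$ and $p^T$ satisfy the hypotheses of Lemma 12. Let $F$ be the transform of $p^T$, and let $F'$ be the output of that lemma.

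Multiplication by $T$ fixes $\Sigma^{-1}\mu$ and adds $\lambda\Pi$ to $\Sigma^{-1}$. In the third metric of (F3), this is a translation of length at most ρ.

Discard the terms of $F'$ whose exponents have norm above $\rho_2$. Each remaining term is the transform of a multiple of a Gaussian. Dividing that density by $T$ gives a multiple of a Gaussian within $\rho_1$ of φ. Let $\tilde p$ be the sum of these quotients.

The terms of $r$, multiplied by $T$, correspond to terms of $F-F'$ whose exponents have norm at most $C\rho\le\rho_2/2$. Consider any other term of $F-F'$. Either its exponent has norm above $\rho_2$, or it comes from another term of $p-\tilde p$ lying within $\rho_1$ of φ. In both cases, by (F3), its exponent is at distance at least $cs$ from the chosen exponents.

Theorem 5(b) and (1) now give $\|Tr/\phi\|_{L^2(\phi)}\le(\ell/s)^{\mathrm{poly}(k)}\varepsilon$. For a polynomial $Q$ of degree at most $m$ with $\|Q\|_{L^2(\phi)}=1$,
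$$\Big|\int Q\,dr\Big|\le\|Tr/\phi\|_{L^2(\phi)}\,\|Q\|_{L^4(\phi)}\,\|1/T\|_{L^4(\phi)}.$$
The last two factors are at most $3^{m/2}$ and 2. Take the supremum over $Q$. ∎

## 6. The algorithm

Fix $s=2^{-\mathrm{poly}(k)}$ so small that $A\cdot10^{k^2}\cdot6ks$ is much smaller than ρ. Let $L=(\ell/s)^{\mathrm{poly}(k)}$ be the factor in Proposition 14.

**Proposition 15.** Let $p$ be as in §5, with all weights at least $4kL\varepsilon$. Given a ρ-cover and a finitely supported ν with $\|\nu-p\|_{\mathcal A}\le\varepsilon$, we can compute:

(a) a $6ks$-cover, which in particular is a $(\rho/2)$-cover;

(b) a nonnegative combination $p'$ of at most $k$ Gaussians with $\|p-p'\|_1\le2^{\mathrm{poly}(k)}L\varepsilon$.

*Proof.* (a) For each reference $H$, compute $\tilde p$. Keep those of its Gaussians that lie within $2\rho$ of $H$ and have weight above $L\varepsilon$.

For the analysis, link two terms of $p-\tilde p$ when their distance is less than $s$. Each connected cluster has diameter less than $2ks$. If a cluster meets the ball of radius $2\rho$ about $H$, Proposition 14 applies to it. The constant term of a transform is the total mass. So the true and fitted weights of that cluster differ by at most $L\varepsilon$.

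It follows that every kept Gaussian is within $2ks$ of a true component. Conversely, the cluster of a true component within ρ of $H$ has fitted weight at least $(4k-1)L\varepsilon$. It therefore contains a kept Gaussian.

Among all kept Gaussians, take a maximal set with pairwise distances above $4ks$. It has at most $k$ members and is a $6ks$-cover.

(b) There are fewer than $k^2$ pairs of new references. So for some $\sigma=10^j\cdot6ks$ with $0\le j\le k^2$, no pair has distance in $(\sigma,10\sigma]$.

Take a maximal subset $H_1,H_2,\dots$ of the new references with pairwise distances above σ. Each true component is within $2\sigma$ of one $H_a$ and more than $8\sigma$ from the others. This gives a decomposition $p=\sum_ap_a$. Each $p_a$ is nonzero, by the proof of (a).

Run Proposition 14 at $H_a$, and work in its coordinates. Choose $\theta\in[3\sigma,4\sigma]$ so that no fitted Gaussian has distance from $H_a$ in $(\theta,\theta+s)$. This is possible because there are at most $k$ fitted Gaussians. Let $\tilde p_a$ be the sum of the fitted terms within θ of $H_a$. Proposition 14 shows that $g=(\widehat{\tilde p_a})_{\le m}$ is within $L\varepsilon$ of $(\widehat{p_a})_{\le m}$.

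Run Fit on $g$ with $R=C\sigma$, $\eta=L\varepsilon$ and $k'=1,2,\dots$, stopping at the first success. The result has no more terms than $p_a$, and its radius is $CA\sigma\le\rho_2$. It is therefore the transform of a nonnegative combination $p_a'$ of Gaussians.

Theorem 5(b), with $J$ the set of all terms, and (1) give $\|p_a-p_a'\|_1\le2^{\mathrm{poly}(k)}L\varepsilon$. Output $p'=\sum_ap_a'$. ∎

### Proof of Theorem 1

Let ν be the empirical measure of the corrupted sample. By (F4), $\|\nu-p\|_{\mathcal A}\le2\varepsilon$ with probability 0.999. This is the only property of the sample that we use.

Put $p_t=p*N(0,tI)$. Since $\mathcal A$ is translation invariant, $\|\nu*N(0,tI)-p_t\|_{\mathcal A}\le2\varepsilon$. We can sample from $\nu*N(0,tI)$ ourselves. So for any $t$ we can construct a finitely supported $\nu_t$ with $\|\nu_t-p_t\|_{\mathcal A}\le3\varepsilon$.

**Small weights.** Put $\varepsilon_j=(16k^2L)^j\varepsilon$. We may assume $\varepsilon_{2k+1}\le1/(10k)$, since otherwise the claimed error bound exceeds 1. Call $j\in\{0,\dots,2k\}$ *good* if no weight lies in $(\varepsilon_j,\varepsilon_{j+1}]$. At least $k+1$ indices are good.

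For a good $j$, remove from $p$ the components of weight at most $\varepsilon_j$. The remaining mixture, smoothed at level $t$, is within $\varepsilon'=4k\varepsilon_j$ of $\nu_t$ in the $\mathcal A$-norm. Its weights exceed $4kL\varepsilon'$. Thus Proposition 15 applies with $\varepsilon'$ in place of ε, at every $t$ for which we have a ρ-cover. The same $L$ is valid because $\log(1/\varepsilon')\le\ell$.

**Annealing.** For each $j$, do the following. Start at $t_0=Cd\kappa^2$. By (F3), the single Gaussian $N(0,t_0I)$ is a ρ-cover at this level. Choose $t_0>t_1>\dots>t_N=0$ with
$$t_i+\kappa^{-1}\le(1+c/\sqrt d)(t_{i+1}+\kappa^{-1}),\qquad N=O(\sqrt d\log(d\kappa)).$$
By (F3), each component moves by at most $\rho/2$ between consecutive levels.

At level $t_i$, Proposition 15(a) turns a ρ-cover into a $(\rho/2)$-cover. This is then a ρ-cover at level $t_{i+1}$. At level 0, apply Proposition 15(b) and normalize the total mass.

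For every good $j$, the result is within $\delta=\ell^{\mathrm{poly}(k)}\varepsilon$ of $p$. Abandon any run in which a subroutine fails or a cover has more than $k$ members.

**Selection.** Estimate the total variation distances between the at most $2k+1$ candidates to within δ, by sampling from them and comparing densities. Output a candidate whose estimated distance to at least $k+1$ candidates, including itself, is at most $3\delta$. Every good candidate qualifies. Every qualifying candidate is within $4\delta$ of a good one, and hence within $5\delta$ of $p$.

**Cost.** There are $\mathrm{poly}(k,d,\ell,\log\kappa)$ subroutine calls. Each is a call to Fit, or a computation of size polynomial in $d^{O(k)}$, $1/\varepsilon$ and $\log\kappa$. Logarithmic amplification makes the total failure probability of the randomized steps less than 0.001. This gives the stated running time.

**Singular covariances.** Let $\Pi_i$ be the projection onto the range of $\Sigma_i$, and put $\pi_i(x)=\Pi_ix+(I-\Pi_i)\mu_i$. By Cramer's rule there is $b\ge d$, polynomial in $d$ and the bit length, with two properties. The coefficients of $\pi_i$ have denominators at most $2^b$, and the nonzero eigenvalues of $\Sigma_i$ are at least $2^{-b}$.

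Run the algorithm on $p_t$ with $t=\varepsilon2^{-10b}$. Suppose the final reference $H_a=N(\mu,\Sigma)$ is within $2\sigma$ of the $i$th smoothed component. By (F3),
$$\tfrac12(\Sigma_i+tI)\preceq\Sigma\preceq2(\Sigma_i+tI),\qquad|(I-\Pi_i)(\mu-\mu_i)|\le\sqrt t.$$
The function $x/(x+\sqrt t)$ is operator monotone. So $\Sigma(\Sigma+\sqrt tI)^{-1}$ is within $2^{b+1}\sqrt t$ of $\Pi_i$.

Rounding by continued fractions therefore recovers $\Pi_i$, and then $\pi_i$, from $H_a$ alone. In particular, all components of $p_a$ have the same map $\pi_i$. Push $p_a'$ forward by this map.

Pushing forward does not increase $L^1$ distance. It sends the smoothed component to $N(\mu_i,\Sigma_i+t\Pi_i)$, which is within $O(\varepsilon)$ of the true one. Do this before the selection step. In that step, compare densities separately on each affine support, since Gaussians with different supports are mutually singular. ∎

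### Proof of Theorem 3

Decrease $s$ by a factor of γ, so that $L=(\ell/\gamma)^{\mathrm{poly}(k)}$. We have $\ell^{\mathrm{poly}(k)}\varepsilon\le2^{\mathrm{poly}(k)}\sqrt\varepsilon$. So the hypothesis on ε ensures $2^{\mathrm{poly}(k)}L\varepsilon\le\gamma$.

All weights are then large enough for a single annealing run with $\varepsilon'=3\varepsilon$. In Proposition 15(b) we have $4\sigma<\gamma$, so each $p_a$ and each $p_a'$ has one term. Their Gaussians are within $O(A\sigma)\le\gamma$ of each other. Their weights differ by at most $2^{\mathrm{poly}(k)}L\varepsilon\le\gamma$. ∎

## 7. Proof of Theorem 4

We use the following result of [DKS17]; see also [DK23, Chapter 8]. Suppose a distribution $D'$ on $\mathbb R$ matches the first $M$ moments of $N(0,1)$ and has $\chi^2(D',N(0,1))\le1$. Let $P_v$ equal $D'$ in an unknown direction $v$ and an independent standard Gaussian on $v^\perp$. For large $d$, any SQ algorithm that distinguishes $P_v$ from $N(0,I)$ needs $2^{d^{\Omega(1)}}$ queries or tolerance $d^{-\Omega(M)}$.

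In the rest of this section, constants may depend on $k$ and $M$. Let ξ follow the $k$-point Gauss–Hermite quadrature rule. Then $\mathbb Eh_n(\xi)=0$ for $1\le n<2k$, and $\mathbb Eh_{2k}(\xi)\ne0$.

For small τ, let $D$ be the law of $\sqrt\tau\,\xi+\sqrt{1-\tau}\,N(0,1)$. This is a mixture of $k$ Gaussians, with Hermite coefficients $\tau^{n/2}\mathbb Eh_n(\xi)$. Put $\delta=\tau^k$. Cramér's bound $|h_n(x)|\le Ce^{x^2/4}$ gives, in $L^2(\phi)$,
$$D/\phi=1+\delta\,\mathbb E[h_{2k}(\xi)]\,h_{2k}+O(\delta\sqrt\tau).$$
Hence $d_{TV}(D,\phi)=\Theta(\delta)$. The moments $m_j=\int x^j\,d(D-\phi)$ vanish for $j<2k$ and are $O(\delta)$ for $j\le M$.

Put $T=\sqrt{\log(1/\delta)}$. Let $Q$ be the polynomial of degree at most $M$ with
$$\int_{-1}^1u^jQ(u)\,du=-m_jT^{-j}\qquad(0\le j\le M).$$
Every right-hand side is $O(\delta T^{-2k})$. So $|Q|=O(\delta T^{-2k})$ on $[-1,1]$. Define
$$D'(x)=D(x)+T^{-1}Q(x/T)\,1_{|x|\le T}.$$

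For small δ we have $D\ge\delta^{2/3}$ on $[-T,T]$, so $D'$ is a probability density. It matches the first $M$ moments of φ. It also satisfies
$$\chi^2(D',\phi)=O(\delta^{3/2})\le1,\qquad d_{TV}(D,D')=O\big(\delta/\log^k(1/\delta)\big).$$

Take δ to be a small constant multiple of $\varepsilon\log^k(1/\varepsilon)$. Then $P_v$ is ε-close to a mixture of $k$ Gaussians that is $\Omega(\varepsilon\log^k(1/\varepsilon))$-far from $N(0,I)$. A learner whose error is less than half this distance distinguishes $P_v$ from $N(0,I)$. ∎

Theorems 1 and 4 leave open the exact exponent of the logarithm, between $k$ and $\mathrm{poly}(k)$.
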